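\documentclass[reqno]{amsart}

\usepackage{amssymb, enumerate, hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\Sph{{\mathbb S}}
\newcommand\cD{{\mathcal D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cU{{\mathcal U}}
\newcommand\ba{{\mathbf a}}
\newcommand\bb{{\mathbf b}}
\newcommand\be{{\mathbf e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Norm inflation and nonexistence for subcritical NLS]{Norm inflation and nonexistence for subcritical NLS on manifolds}
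\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $\R^N$, the equation $iu_t+\Delta u+\lambda |u|^\alpha u=0$ is well posed in $H^s$, $0<s<1$, whenever scaling allows it. We show that one stable closed geodesic destroys this property. Let $0<\alpha\le 1$ and $\lambda\in\R\setminus\{0\}$. On the sphere $\Sph^N$, and on every $N$-dimensional manifold with a nonresonant elliptic closed geodesic, norm inflation occurs in every subcritical or critical space $H^s$ with $0<s<(N-1)/4$, $s\ne1$. If the manifold is compact, and if $N\le 3$ or the nonlinearity is smoothed at the origin, then a generic initial value has no local solution in $H^s$. The exponent $(N-1)/4$ is sharp on $\Sph^2$ and $\Sph^3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with existence and continuous dependence in $H^s(M)$ for the nonlinear Schr\"odinger equation
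\begin{equation} \label{NLS} \tag{NLS}
\begin{cases}
iu_t+\Delta u+g(u)=0,\\ u(0)=\varphi,
\end{cases}
\end{equation}
where $M$ is a smooth, complete Riemannian manifold of dimension $N\ge2$. The nonlinearity is
\begin{equation} \label{Hg}
g(u)=\lambda(\kappa+|u|^2)^{\frac\alpha2}u,\qquad \lambda\in\R\setminus\{0\},\quad \kappa\ge0,\quad 0<\alpha\le1 .
\end{equation}
It is a pure power if $\kappa=0$, and it is smooth if $\kappa>0$. We only consider exponents that are subcritical or critical for the scaling, that is,
\begin{equation} \label{Hs}
0<s<\frac N2,\qquad \alpha\le\frac4{N-2s}.
\end{equation}
In the Euclidean space, local existence is due to Cazenave and Weissler and to Kato, and continuous dependence to Cazenave, Fang and Han.

\begin{thm}[\cite{CW,KatoHs,CFH}] \label{Euc}
Let $M=\R^N$ and $s<1$. Assume~\eqref{Hg}--\eqref{Hs}, with $\kappa=0$ in the critical case. Every $\varphi\in H^s(\R^N)$ has a neighborhood on which, for some $T>0$, problem~\eqref{NLS} has a continuous solution map with values in $C([0,T],H^s(\R^N))$.
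\end{thm}

On curved manifolds, the solution map may fail to be \emph{uniformly} continuous on bounded sets in the subcritical range. This was discovered by Burq, G\'erard and Tzvetkov~\cite{BGTinst}. Their instability is a decoherence of phases, in which the $H^s$ norms stay essentially constant. It leaves open whether solutions exist and depend continuously on the initial value, as in Theorem~\ref{Euc}. We show that both properties fail.

Our geometric assumption is the following.
\begin{enumerate}[(G)]
\item Either $M$ is the round sphere $\Sph^N$, or $M$ contains a \emph{nonresonant elliptic} closed geodesic. By this we mean a simple closed geodesic with orientable normal bundle, whose linearized Poincar\'e map has eigenvalues $e^{\pm2\pi i\omega_1},\dots,e^{\pm2\pi i\omega_{N-1}}$, where the real numbers $1,\omega_1,\dots,\omega_{N-1}$ are linearly independent over $\mathbb Q$.
\end{enumerate}
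Such a geodesic is obtained by prescribing the metric $(1-\sum\omega_j^2y_j^2)\,dx^2+|dy|^2$ near a circle $\{y=0\}$, $x\in\R/2\pi\Z$. Thus every manifold carries a metric that satisfies~(G), and on $\R^N$ it can be taken Euclidean outside a ball.

We use a broad notion of solution, so that no uniqueness theorem is needed. A \emph{weak solution} of~\eqref{NLS} on $[0,T]$ is a weakly continuous map $u:[0,T]\to L^2(M)$ with $u(0)=\varphi$, which satisfies the equation in the sense of distributions and the inequality $\|u(t)\|_{L^2}\le\|\varphi\|_{L^2}$. If $M$ is compact, this inequality is automatic when $u\in L^{\alpha+2}((0,T)\times M)$, as one sees by applying $e^{\varepsilon\Delta}$ to the equation. If in addition $\lambda<0$ or $\alpha<4/N$, Galerkin's method gives a global weak solution for every smooth $\varphi$.

Here are our two main results.

\begin{thm} \label{Infl}
Assume~\eqref{Hg}, \eqref{Hs}, {\rm (G)} and
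\begin{equation} \label{Hrange}
s<\frac{N-1}4,\qquad s\ne1 .
\end{equation}
For every $\varepsilon>0$, there exist $\varphi\in C^\infty_{\rm c}(M)$ and $0<T<\varepsilon$ such that $\|\varphi\|_{H^s}<\varepsilon$ and every weak solution of~\eqref{NLS} on $[0,T]$ satisfies $\|u(T)\|_{H^s}>1/\varepsilon$.
\end{thm}

\begin{thm} \label{Nonex}
Under the assumptions of Theorem~$\ref{Infl}$, suppose that $M$ is compact and that $\kappa>0$ or $N\le3$. There exists a dense $G_\delta$ subset of $H^s(M)$ such that, for $\varphi$ in this set and for any $T>0$, problem~\eqref{NLS} has no weak solution in $L^\infty((0,T),H^s(M))$.
\end{thm}

These results hold in the defocusing case, and for arbitrarily small $\alpha$. If $N\ge5$, condition~\eqref{Hrange} covers the whole interval $0<s<1$ of Theorem~\ref{Euc}. If $N\ge10$, it covers the space $H^2$ of Kato's theory~\cite{Kato}. In low dimensions, we obtain the exact threshold on the sphere.

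\begin{cor} \label{Sharp}
Assume~\eqref{Hg} and let $M=\Sph^N$ with $N=2$ or $N=3$.
\begin{enumerate}[{\rm (i)}]
\item If $0<s<(N-1)/4$, then the conclusions of Theorems~$\ref{Infl}$ and~$\ref{Nonex}$ hold.
\item If $(N-1)/4<s<1$, then on every ball of $H^s(\Sph^N)$ and for some $T>0$, problem~\eqref{NLS} has a continuous solution map with values in $C([0,T],H^s(\Sph^N))$.
\end{enumerate}
\end{cor}

The earlier results are of two kinds. Failure of uniform continuity is proved in~\cite{BGTinst} for the cubic equation in $H^s(\Sph^2)$ with $s<1/4$, and for the nonlinearity~\eqref{Hg} with $\kappa=1$ in $H^1(\Sph^6)$. See also Banica~\cite{Banica}, and Thomann~\cite{Thomann} for surfaces with a stable closed geodesic. Norm inflation with $s>0$ is known below the scaling exponent $N/2-2/\alpha$, where it comes from concentration at a point~\cite{CCT,BGTmulti,AC}. The recent paper~\cite{QSZZ}, which treats $\Sph^2$ and $\alpha\ge2$, has the same dividing line: norm inflation below the scaling exponent, and failure of uniform continuity between that exponent and $1/4$. As far as we know, the only previous nonexistence results for~\eqref{NLS} in the subcritical range $s>0$ are those caused by the lack of smoothness of $g$. They require $\kappa=0$ and $s\ge\alpha+7/2$; see~\cite{PT} and the references therein. Part~(ii) of Corollary~\ref{Sharp} is a simple consequence of the bilinear estimates of~\cite{BGTbil,BGTmulti}, and we include it to show that~(i) is sharp.

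The proof of Theorem~\ref{Infl} uses finitely many Gaussian beams that travel along the geodesic, with frequencies $\Lambda\xi_0,\dots,\Lambda\xi_J$ where $\Lambda\to\infty$. A beam of size $1$ in $H^s$ has amplitude $\Lambda^{(N-1)/4-s}$, so the nonlinearity acts in a very short time. We choose the $\xi_j$ so that the beams have exactly one resonance. It has high order, and it exchanges mass between two groups of beams that have the same energy but very different $H^s$ norms. It is active because $g$ is not a polynomial. However, it is so weak that the nonlinear frequency shifts would stop the exchange almost at once.

The main idea is to compensate for these shifts. We shorten the beam of lowest frequency to an intense pulse, and we superpose on it a second pulse, which travels at the same speed and spreads slowly. Both pulses are negligible in $H^s$. As the second one spreads, it changes the frequency of the first, and the system remains at resonance by transferring mass from one group to the other.

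Several ingredients are borrowed. The beams are classical~\cite{Ralston,Zelditch}. Designing a resonant set of frequencies in order to make a Sobolev norm grow is the idea of~\cite{CKSTT}, and single resonances of higher order are used in~\cite{GT,Giuliani}. Locking at resonance under a slow drift is the principle of the synchrotron~\cite{McMillan}. We remove the nonresonant terms by the methods of weakly nonlinear geometric optics~\cite{JMR,CDS}. Baire's theorem is combined with norm inflation in~\cite{ST}.

Some questions remain open. The case $s=1$ is beyond our method, since conservation of energy prevents norm inflation. In particular, we do not decide whether finite energy solutions are unique on $\Sph^N$, $N\ge6$. The assumption $\alpha\le1$ is essential to our comparison of a weak solution with a bounded one (Lemma~\ref{Weak}), and we do not know if it can be removed. We do not treat the endpoint $s=(N-1)/4$. Finally, the assumption that $\kappa>0$ or $N\le3$ in Theorem~\ref{Nonex} only serves to provide bounded local solutions for a dense set of initial values.

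Section~\ref{SBeams} contains the construction of the beams and the choice of their frequencies. We study the averaged system in Section~\ref{SAver}, and derive approximate solutions from it in Section~\ref{SApp}. The two theorems are proved in Section~\ref{SProof}, and the corollary in Section~\ref{SCor}.

\medskip
\noindent{\bf Notation.}\quad
We let $d=N-1$ and $\|u\|_{H^s}=\|(1-\Delta)^{s/2}u\|_{L^2}\in[0,\infty]$. The circle $\T=\R/2\pi\Z$ and all tori carry their Haar probability measure. We write $\cS=C^\infty(\T,\cS(\R^d))$, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\T\times\R^d)$. For functions on $M$ that depend on the large parameter $\Lambda$, the symbols $O$ and $o$ refer to the norm
\[
\|f\|_*=(2\pi)^{-\frac12}\Lambda^{\frac d4}\|f\|_{L^2(M)}
\]
as $\Lambda\to\infty$, and they are uniform in time.

\section{Gaussian beams and their frequencies} \label{SBeams}

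Multiplying the metric by a constant changes $\lambda$ and the unit of time, and replaces the $H^s$ norm by an equivalent one. We may therefore assume that the geodesic has length $2\pi$. On $\Sph^N$, we take a great circle. An orthonormal frame of the normal bundle defines Fermi coordinates $(x,y)\in\T\times\R^d$, for small $|y|$. In these coordinates the volume density is $1+O(|y|^2)$, the first order coefficients of $\Delta$ are $O(|y|)$, and the inverse metric satisfies
\[
{\rm g}^{xx}=1+{\mathsf R}(x)y\cdot y+O(|y|^3),\quad {\rm g}^{xy}=-{\mathsf B}(x)y+O(|y|^2),\quad {\rm g}^{yy}=I+O(|y|^2),
\]
where $\mathsf R$ is symmetric and $\mathsf B$ is antisymmetric. On the sphere we use a parallel frame, so that ${\mathsf R}=I$ and ${\mathsf B}=0$.

Fix a smooth cut-off function $\zeta(y)$, with small support and equal to $1$ near $0$. Given $m\in\Z$ and $h=h(x,Y)$, we set
\[
W_mh(x,y)=\zeta(y)e^{imx}h(x,\Lambda^{\frac12}y),
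\]
so that $\|W_mh\|_*\le C\|h\|_{L^2}$ and $\|W_mh\|_*\to\|h\|_{L^2}$. For $\xi\in\R$, we define the symmetric operators
\begin{align*}
\cD_\xi&=-i\partial_x+i{\mathsf B}Y\cdot\nabla_Y+\xi\,{\mathsf R}Y\cdot Y,\\
\cL_\xi&=2\xi(-i\partial_x+i{\mathsf B}Y\cdot\nabla_Y)-\Delta_Y+\xi^2\,{\mathsf R}Y\cdot Y .
\end{align*}
If $m/\Lambda$ is bounded and $h$ is bounded in $\cS$, Taylor's formula yields
\begin{align}
-\Delta W_mh&=W_m\bigl(m^2h+\Lambda\cL_{m/\Lambda}h+\Lambda^{\frac12}\cL'_{m/\Lambda}h\bigr)+O(1), \label{Lap}\\
\nabla x\cdot\nabla W_mh&=iW_m\bigl(mh+\cD_{m/\Lambda}h\bigr)+O(\Lambda^{-\frac12}). \label{Grad}
\end{align}
Here $\cL'_\xi$ is a differential operator in $Y$, with coefficients polynomial in $Y$ and smooth in $x$, which reverses parity in $Y$. The next lemma is classical~\cite{Ralston,Zelditch}. We recall its proof in order to have the exact form that we need.

\begin{lem} \label{Beams}
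There exist $\beta\in\R$, a countable set ${\mathcal E}\subset\R$ and a Gaussian
\[
\chi(x,Y)=\chi(x,0)e^{iQ(x)Y\cdot Y}\in\cS,\qquad \im Q>0,\qquad \|\chi(x,\cdot)\|_{L^2(\R^d)}=1,
\]
with the following properties. For $\xi>0$, let $\chi_\xi(x,Y)=\xi^{d/4}\chi(x,\xi^{1/2}Y)$ and $\chi_{-\xi}=\overline{\chi_\xi}$.
\begin{enumerate}[{\rm (i)}]
\item For $\xi\ne0$, the space $L^2(\T\times\R^d)$ has an orthonormal basis ${\mathcal B}_\xi\subset\cS$ of eigenfunctions of $\cL_\xi-2\beta|\xi|$, with eigenvalues in $|\xi|{\mathcal E}$. It contains $\chi_\xi$, whose eigenvalue is $0$. For a nonresonant geodesic, no other element has eigenvalue $0$. On the sphere, $\chi$ is independent of $x$, and the other elements with eigenvalue $0$ are orthogonal to all functions independent of $x$.
\item If $m/\Lambda\to\xi\ne0$, then there exists $h_\Lambda\to\chi_\xi$ in $\cS$ such that $f_m=W_mh_\Lambda$ satisfies
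\begin{equation} \label{Quasi}
(\Delta+\mu(m))f_m=O(1),\qquad \mu(m)=m^2+2\beta|m| .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By dilation in $Y$ and complex conjugation, it suffices to consider $\xi=1$ and $\Lambda=m$. Let $(h_\iota)_{\iota\in\mathbb N^d}$ be the Hermite basis. On the sphere, $\cL_1=-2i\partial_x-\Delta_Y+|Y|^2$, and $\cL'_1=0$ because the metric is even in $y$. The lemma then holds with $\beta=d/2$, $\chi=h_0$ and the basis $e^{iqx}h_\iota$, $q\in\Z$, whose eigenvalues are $2(q+|\iota|)$.

In the other case, write $\frac12\cL_1=-i\partial_x+H(x)$. The operator $H(x)$ is the quantization of the quadratic Hamiltonian of the Jacobi equation. Thus the propagator ${\mathcal W}(x)$ of $i\partial_xh=H(x)h$ is metaplectic, and ${\mathcal W}(2\pi)$ quantizes the linearized Poincar\'e map. This map is symplectically conjugate to a product of plane rotations. After changing the signs of some $\omega_j$, it follows that
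\[
{\mathcal W}(2\pi)=\cM_0e^{-2\pi i(\beta+{\mathcal N})}\cM_0^{-1},\qquad {\mathcal N}h_\iota=(\omega\cdot\iota)h_\iota,
\]
with $\beta\in\R$ and $\cM_0$ metaplectic. The family $\cM(x)={\mathcal W}(x)\cM_0e^{ix(\beta+{\mathcal N})}$ is $2\pi$-periodic, and $(\cL_1-2\beta)\cM=2\cM(-i\partial_x+{\mathcal N})$. Property~(i) follows with $\chi=\cM h_0$ and the basis $e^{iqx}\cM h_\iota$, whose eigenvalues are $2(q+\omega\cdot\iota)$.

Next, $\cL_1'\chi$ is the product of $\chi$ with an odd polynomial in $Y$. Hence it is a finite sum of terms $c_\iota(x)\cM h_\iota$ with $|\iota|$ odd. For these $\iota$, the operator $-i\partial_x+\omega\cdot\iota$ is invertible on $C^\infty(\T)$. Therefore $(\cL_1-2\beta)\chi'=-\cL'_1\chi$ has a solution $\chi'\in\cS$, and~\eqref{Quasi} follows from~\eqref{Lap} with $h=\chi+m^{-1/2}\chi'$.
\end{proof}

We now choose the frequencies. We denote by $\be_0,\dots,\be_J$ the canonical basis of $\Z^{J+1}$.

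\begin{lem} \label{Freq}
Let $s>0$, $s\ne1$ and $\eta>0$. There exist $J\ge6$, $\xi\in\R^{J+1}$ and $k\in\Z^{J+1}$, with $k_0=2$ and $k_j=\pm1$ for $j\ge1$, such that the following properties hold.
\begin{enumerate}[{\rm (a)}]
\item $\sum k_j=\sum k_j\xi_j=\sum k_j\xi_j^2=\sum k_j\sgn\xi_j=0$.
\item The $|\xi_j|$ are distinct, and $0<\xi_0<|\xi_j|$ for $j\ge1$.
\item $\xi_0^{2s}+\Sigma_-\le\eta\Sigma_+$, where $\Sigma_\pm=\sum_{k_j=\pm1}|\xi_j|^{2s}$.
\item If $n\in\Z^{J+1}$, $\sum n_j=1$, and $n$ is congruent to no $\be_j$ modulo $\Z k$, then
\[
P_n(\xi):=\sum n_j\xi_j^2-\Bigl(\sum n_j\xi_j\Bigr)^2\ne0 .
\]
\item $2q(\xi_0-\xi_j)\notin|\xi_j|{\mathcal E}$ for all $j\ge1$ and $q\in\Z\setminus\{0\}$.
\item Given any real function $\mu_*(\Lambda)=o(\Lambda^2)$, there exist integers $m_j(\Lambda)$ such that $m_j/\Lambda\to\xi_j$, $\sum k_jm_j=0$ and $\sum k_j\mu(m_j)=\mu_*+O(1)$.
\end{enumerate}
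\end{lem}

\begin{proof}
Let $L$ be a large integer. We take $2L^2+6$ indices with $k_j=1$ and $2L^2+8$ indices with $k_j=-1$, so that $\sum k_j=0$. Consider two lists. The first one consists of $L^2$ copies of $1$ and $L^2$ copies of $-1$, and the second one of $L$ and $-L$. They have the same sum and the same sum of squares, while the sums of the $2s$-th powers of the moduli are $2L^2$ and $2L^{2s}$. We assign the list for which this last sum is larger to indices with $k_j=1$, and the other list to indices with $k_j=-1$. All the remaining coordinates, including $\xi_0$, are set to $0$. This defines a point $\xi^*$ of the cone
\[
{\mathcal C}=\{\xi\in X;\ {\mathsf q}(\xi)=0\},\qquad X=\{k\cdot\xi=0\},\qquad {\mathsf q}(\xi)=\sum k_j\xi_j^2 .
\]
Since $s\ne1$, we may fix $L$ so that~(c) holds strictly at $\xi^*$.

Near $\xi^*$, the two equations of $\mathcal C$ can be solved for two coordinates whose values at $\xi^*$ are $1$ and $-1$, and the other coordinates are free. We perturb the vanishing coordinates so that exactly $L^2+2$ of the $\xi_j$ with $k_j=1$ and exactly $L^2+4$ of those with $k_j=-1$ are positive, and so that $0<\xi_0<|\xi_j|$ for $j\ge1$. We obtain a nonempty open set $\mathcal O$ of regular points of $\mathcal C$, on which~(a), (c) and the second part of~(b) hold.

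The restriction of $\mathsf q$ to $X$ has rank $J-1\ge3$, hence is irreducible. Therefore a polynomial that vanishes on a nonempty open subset of $\mathcal O$ is divisible by $\mathsf q$ on $X$. The first part of~(b), and~(e), ask that countably many nonzero linear forms on $X$ do not vanish at $\xi$. By Baire's theorem, we obtain~(a)--(e) as soon as we know that no $P_n$ as in~(d) is a multiple of $\mathsf q$ on $X$.

Suppose $P_n=c\,{\mathsf q}$ on $X$, and let $n'=n-ck$. For some vector $l$,
\[
\sum n'_j\xi_j^2=(n\cdot\xi)^2+(k\cdot\xi)(l\cdot\xi)\qquad\text{on }\R^{J+1}.
\]
The right-hand side has rank at most $3$, so $n'$ has at most three nonzero entries. In particular, $c\in\Z$. Moreover $P_{n'}=P_n-c\,{\mathsf q}=0$ on $X$. Since any three coordinates are independent on $X$, we deduce that $P_{n'}$ vanishes identically. Together with $\sum n'_j=1$, this forces $n'=\be_j$ for some $j$, which is excluded.

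It remains to prove~(f). Select three disjoint pairs of indices $(i_r,j_r)$, $r=1,2,3$, with $k_{i_r}=1$, $k_{j_r}=-1$ and $\xi_{i_r},\xi_{j_r}>0$. Write $x_r=m_{i_r}-m_{j_r}$. By the prime number theorem, there are integers $m_j=\Lambda\xi_j+o(\Lambda)$ such that $|x_1|=p_0p_1$, $|x_2|=p_0p_2$ and $p_0\nmid x_3$, where $p_0,p_1,p_2$ are distinct primes comparable to $\Lambda^{1/2}$. By modifying a seventh $m_j$ by $o(\Lambda)$, we achieve $\sum k_jm_j=0$. Adding an integer $q_r=o(\Lambda)$ to both members of the $r$-th pair preserves this relation, and adds $2q_rx_r$ to $\sum k_j\mu(m_j)$. By~(a), it thus suffices to write any integer $K=o(\Lambda^2)$ as $\sum q_rx_r$ with $q_r=o(\Lambda)$. Choose $0\le q_3<p_0$ such that $p_0$ divides $K-q_3x_3$. Then choose $0\le q_1<p_2$ such that $p_0p_2$ divides $K-q_3x_3-q_1x_1$. The quotient $q_2$ of this number by $x_2$ is $o(\Lambda)$, as required.
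\end{proof}

\section{Transfer of mass in the averaged system} \label{SAver}

In this section and the next one, we fix $0<\eta<1/4$ and $J,k,\xi$ given by Lemma~\ref{Freq}, and we write $\chi_j=\chi_{\xi_j}$. The set $\Gamma=\{\theta\in\T^{J+1};\ k\cdot\theta=0\}$ is a torus, whose characters are the $e^{in\cdot\theta}$ with $n\in\Z^{J+1}/\Z k$. Let
\[
p=1+\frac\alpha2,\qquad G(z)=\frac\lambda p|z|^{2p},\qquad F(z)=\partial_{\overline z}G(z)=\lambda|z|^\alpha z .
\]
Given $b\in\C$ and $a=(a_0,a')\in\C\times\C^J$, we set
\begin{gather*}
\cU(b,a)=be^{i(\theta_0+\phi)}\chi_0+\sum_{j=0}^Ja_je^{i\theta_j}\chi_j,\\
\cH(b,a)=\int_\Gamma\int_\T\int_{\T\times\R^d}G(\cU(b,a))\,dx\,dY\,d\phi\,d\theta .
\end{gather*}
The function $\cH$ is $C^2$ and homogeneous of degree $2p$. It depends on $b$ through $|b|$ only, and it is invariant under $a_j\mapsto e^{i\theta_j}a_j$ for $\theta\in\Gamma$. Since $k_0=2$, it is even in $a_0$, and so
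\begin{equation} \label{Even}
\partial_{\overline{a_0}}\cH(b,0,a')=0 .
\end{equation}

In the next section, $a_0$ will be the amplitude of a pulse that occupies a fraction $\ell$ of the geodesic. The spreading pulse will have mass $\rho_0$, and will occupy a fraction $\ell r$. This leads to the Hamiltonian
\[
\cK(r,a)=\ell\,\cH(b,a)+\ell(r-1)\cH(b,0,a')+(1-\ell r)\cH(0,0,a')-\ell\delta|a_0|^2,
\]
where $b=(\rho_0/(\ell r))^{1/2}$ and $\delta\in\R$ is a detuning, and to the system
\begin{equation} \label{ODE}
i\ell\frac{da_0}{d\tau}+\partial_{\overline{a_0}}\cK=0,\qquad i\frac{da_j}{d\tau}+\partial_{\overline{a_j}}\cK=0\quad(j\ge1),\qquad r=1+\gamma\tau .
\end{equation}

\begin{lem} \label{Transfer}
There exist $\rho_0,\ell,\gamma,\tau_*>0$ and $\delta\in\R$, with $\ell(1+\gamma\tau_*)<1$ and $\rho_0$ bounded in terms of $\alpha$ alone, such that~\eqref{ODE} has a solution on $[0,\tau_*]$ of the form
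\begin{equation} \label{Actions}
\ell|a_0|^2=2\sigma,\qquad |a_j|^2=\sigma\ \text{ if }k_j=1,\qquad |a_j|^2=1-\sigma\ \text{ if }k_j=-1,
\end{equation}
where $0<\sigma(\tau)<1$, $\sigma(0)\le2\eta$ and $\sigma(\tau_*)\ge1/4$.
\end{lem}

\begin{proof}
The function $\cK$ depends on the arguments of the $a_j$ only through $\Theta=\sum k_j\arg a_j$. Thus the flow preserves the form~\eqref{Actions} as long as $0<\sigma<1$. Considering $\cK$ as a function of $(r,\sigma,\Theta)$, the system reduces to
\begin{equation} \label{Red}
\frac{d\sigma}{d\tau}=-\partial_\Theta\cK,\qquad \frac{d\Theta}{d\tau}=\partial_\sigma\cK .
\end{equation}

{\sc Step 1.} \emph{The expansion of $\cK$ as $\ell\to0$.} Let $\rho=\rho_0/r$ and $c=\ell^{1/2}a_0$. We work in compact subsets of $\{\rho>3,\ 0<\sigma<1\}$, where $w=c+\rho^{1/2}e^{i\phi}$ is bounded away from $0$. By homogeneity, $\ell^p\cH(b,a)=\cH(\rho^{1/2},c,\ell^{1/2}a')$. This is the integral of
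\[
G(w\chi_0)(1+Z)^p(1+\overline Z)^p,\qquad Z=\ell^{\frac12}\sum_{j\ge1}\frac{a_j\chi_j}{w\chi_0}e^{i(\theta_j-\theta_0)} .
\]
By Lemma~\ref{Freq}~(b), the quotients $\chi_j/\chi_0$ are bounded. Hence $Z$ is uniformly small, and we may expand in binomial series, which can be differentiated term by term. A monomial $\prod_{j\ge1}a_j^{n_j}\overline{a_j}^{\,n'_j}$ survives the integration over $\Gamma$ only if $n-n'$ is a multiple of $(k_1,\dots,k_J)$.

The monomials with $n=n'$ give a function independent of $\Theta$, which equals $G_0\Phi(\rho,2\sigma)+O(\ell)$. Here $G_0=\int G(\chi_0)\ne0$ and
\[
\Phi(\rho,I)=\int_\T|I^{\frac12}+\rho^{\frac12}e^{i\phi}|^{2p}\,d\phi=\sum_{n\ge0}\binom pn^2I^n\rho^{p-n}.
\]
The other monomials add up to
\begin{equation} \label{Res}
2\ell^{\frac J2}\re\Bigl(G_1\prod_{k_j=1}a_j\prod_{k_j=-1}\overline{a_j}\int_\T|w|^{\alpha-J}w^2\,d\phi\Bigr)+O(\ell^{\frac J2+1}),
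\end{equation}
where, with $J_\pm=J/2\mp1$,
\[
G_1=\frac\lambda p\binom p{J_+}\binom p{J_-}J_+!\,J_-!\int|\chi_0|^{\alpha-J}\chi_0^2\prod_{k_j=1}\chi_j\prod_{k_j=-1}\overline{\chi_j}\ dx\,dY .
\]
The argument of $\chi_j$ is $\sgn\xi_j\,\arg\chi(x,0)+\xi_j\re Q(x)Y\cdot Y$. By Lemma~\ref{Freq}~(a), the last integrand is therefore positive. Since $p$ is not an integer, $G_1$ is real and nonzero. Moreover, setting $q=(\alpha-J)/2$,
\[
\int_\T|w|^{\alpha-J}w^2\,d\phi=c^2\sum_{n\ge0}\binom{q+2}{n+2}\binom qn|c|^{2n}\rho^{q-n},
\]
and every term of the series is positive because $q+2<0$. Thus the leading term in~\eqref{Res} is $\ell^{J/2}G_2(r,\sigma)\cos\Theta$, where $G_2$ is smooth and does not vanish.

The second and third terms of $\cK$ do not depend on $\Theta$. The second one is covered by the preceding expansion with $c=0$. For the third one, we claim that $\cH(0,0,a')$ is $C^3$ when no $a_j$, $j\ge1$, vanishes. Indeed, the third derivatives of $G$ are continuous on $\C\setminus\{0\}$ and bounded by $C|z|^{\alpha-1}$. The angles $\theta_1,\dots,\theta_J$ are independent on $\Gamma$, and $|z+e^{i\vartheta}|\ge|\sin(\vartheta-\arg z)|$. Hence
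\[
\int_\Gamma|\cU(0,0,a')|^{-\nu}\,d\theta\le C_\nu\bigl(\max_{j\ge1}|a_j\chi_j|\bigr)^{-\nu},\qquad 0\le\nu<1 .
\]
Taking $\nu>1-\alpha$, we see that the third derivatives of $G(\cU)$ with respect to $a'$ are uniformly integrable in $\theta$. Their integrals are $O(\max_j|\chi_j|^{2p})$, and the claim follows by Vitali's theorem and dominated convergence.

We now choose $\delta=\ell^{-\alpha/2}G_0C_*$, where $C_*=\partial_I\Phi(4,1)$. We have shown that
\begin{equation} \label{Split}
\ell^{\frac\alpha2}\cK=\cK_0(r,\sigma)+\ell^{\frac J2}\cK_1(r,\sigma,\Theta),
\end{equation}
where, locally in $C^3$ as $\ell\to0$,
\[
\cK_0\to G_0\bigl(\Phi(\rho,2\sigma)+(r-1)\rho^p-2C_*\sigma\bigr),\qquad \cK_1\to G_2\cos\Theta .
\]

{\sc Step 2.} \emph{A curve of nondegenerate extrema.} The series for $\Phi$ shows that $\partial_I^2\Phi>0$ and $\partial_I\Phi\ge p^2\rho^{\alpha/2}$. Since $\partial_I\Phi(4,2\eta)<C_*$, there is a least $\rho_0>4$ such that $\partial_I\Phi(\rho_0,2\eta)=C_*$, and $\rho_0\le(C_*/p^2)^{2/\alpha}$. Let $\rho_1$ be the largest $\rho\in[4,\rho_0)$ such that $\partial_I\Phi(\rho,1)=C_*$, and let $r_*=\rho_0/\rho_1$. For $1\le r\le r_*$, the equation $\partial_I\Phi(\rho_0/r,2\sigma)=C_*$ has a unique solution $\sigma_*(r)\in[\eta,1/2]$. It is smooth, with $\sigma_*(1)=\eta$ and $\sigma_*(r_*)=1/2$.

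Choose $\Theta_*\in\{0,\pi\}$ so that $-G_0G_2\cos\Theta_*>0$. By~\eqref{Split}, the critical points of $\cK(r,\cdot)$ are the solutions of
\[
\partial_\sigma\cK_0+\ell^{\frac J2}\partial_\sigma\cK_1=0,\qquad\partial_\Theta\cK_1=0 .
\]
In the limit $\ell=0$, this system has the nondegenerate solution $(\sigma_*(r),\Theta_*)$. For small $\ell$, the implicit function theorem provides a $C^2$ curve of critical points $X_*(r)$, $1\le r\le r_*$, uniformly close to $(\sigma_*(r),\Theta_*)$. At these points, the Hessian determinant of~\eqref{Split} is
\[
\ell^{\frac J2}\bigl(-4G_0G_2\cos\Theta_*\,\partial_I^2\Phi+o(1)\bigr)>0 .
\]
We fix $\ell<1/r_*$ so small that the Hessian is definite along $X_*$, and that the first component of $X_*$ stays within $\eta/2$ of $\sigma_*$.

{\sc Step 3.} \emph{The solution follows the curve.} Let $\tau_*=(r_*-1)/\gamma$ and write~\eqref{Red} as $X'={\mathbb J}\nabla\cK$, where $X=(\sigma,\Theta)$ and ${\mathbb J}^2=-I$. Let $X=X_*(r)+\widetilde X$ be the solution with $\widetilde X(0)=0$. The motion of $\widetilde X$ is Hamiltonian, with Hamiltonian
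\[
h(r,\widetilde X)=\cK(r,X_*+\widetilde X)-\cK(r,X_*)+\gamma\,{\mathbb J}\partial_rX_*\cdot\widetilde X .
\]
Since $\cK$ is $C^3$ and $X_*(r)$ is a nondegenerate extremum for every $r$, we have, for small $\widetilde X$ and with $C$ independent of $\gamma$,
\[
|\widetilde X|^2\le C(|h|+\gamma^2),\qquad|\partial_rh|\le C(|\widetilde X|^2+\gamma^2).
\]
Along the solution, $dh/d\tau=\gamma\partial_rh$. As $\gamma\tau\le r_*-1$, Gronwall's lemma and a continuity argument give $|\widetilde X|\le C\gamma$ on $[0,\tau_*]$. The result follows by fixing $\gamma$ sufficiently small.
\end{proof}

\section{Approximate solutions} \label{SApp}

We fix the parameters and the solution $a(\tau)$ of Lemma~\ref{Transfer}. We consider a function $\Omega=\Omega(\Lambda)$ such that
\begin{equation} \label{Om}
\Omega\to\infty,\qquad\Omega/\Lambda\to0,\qquad\Omega^2/\Lambda\ \text{ has a limit in }[0,\infty],
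\end{equation}
and we set $\tau=\Omega t$, $T=\tau_*/\Omega$ and $\cP=i\partial_t+\Delta$.

\begin{lem} \label{Approx}
There is a constant $C_0$ with the following property. For every $\varepsilon>0$, there exist functions $U,U_0,\dots,U_J$ on $[0,T]\times M$, depending on $\Lambda$, of class $C^1$ in $t$ and $C^\infty$ in space, and supported in a fixed compact set, such that
\begin{gather}
\limsup_{\Lambda\to\infty}\ \sup_{0\le t\le T}\bigl(\|U(t)\|_{L^\infty}+\|U(t)\|_*\bigr)\le C_0, \label{Ap1}\\
\limsup_{\Lambda\to\infty}\int_0^T\|\cP U+\Omega F(U)\|_*\,dt\le\varepsilon, \label{Ap2}
\end{gather}
and $U=\sum U_j+o(1)$, where
\begin{equation} \label{Ap3}
\|U_0\|_*\le\sqrt2+\sqrt{\rho_0}+o(1),\qquad\|U_j\|_*=|a_j(\tau)|+o(1)\quad(j\ge1).
\end{equation}
Moreover, for every continuous function $f$ of polynomial growth,
\begin{equation} \label{Ap4}
\Bigl\|f\bigl(\Lambda^{-2}(1-\Delta)\bigr)\sum_jU_j\Bigr\|_*^2=\sum_j|f(\xi_j^2)|^2\|U_j\|_*^2+o(1).
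\end{equation}
\end{lem}

\begin{proof}
Let $m_j$ be given by Lemma~\ref{Freq}~(f) with $\mu_*=2\Omega\delta$. Set $\nu_j=\mu(m_j)$ for $j\ge1$, and define $\nu_0$ by $\sum k_j\nu_j=0$. It follows that $(m_jx-\nu_jt)_{0\le j\le J}\in\Gamma$ for all $x$ and $t$, and that
\begin{equation} \label{Detune}
\nu_0=\mu(m_0)-\Omega\delta+O(1).
\end{equation}
The pulses travel at the speed ${\rm v}=2m_0+2\beta'$, where $\beta'=\langle\cD_{\xi_0}\chi_0,\chi_0\rangle\in\R$. We let $z\in(-\pi,\pi]$ be the representative of $x-{\rm v}t$, and we set
\[
S(\tau,z)=\frac{\gamma z^2}{4r},\qquad r=1+\gamma\tau,
\]
so that $S_\tau+S_z^2=0$.

{\sc Step 1.} \emph{The action of $\cP$ on a modulated beam.} Let $l\in\Z$, $\nu\in\R$, $m/\Lambda\to\xi$ and $h_\Lambda\to h$ in $\cS$. Let $c(\tau,z)$ be a fixed function on $[0,\tau_*]\times\T$, of class $C^1$ in $\tau$ and smooth in $z$, which vanishes near $z=\pi$ if $l\ne0$. Consider
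\begin{equation} \label{Wave}
w=c(\tau,z)e^{il\Omega S-i\nu t}W_mh_\Lambda .
\end{equation}
Each derivative in $z$ of $ce^{il\Omega S}$ costs at most a factor $\Omega$. Furthermore, $(|\nabla x|^2-1)W_mh_\Lambda=O(\Lambda^{-1})$ and $(\Delta x)W_mh_\Lambda=O(\Lambda^{-1/2})$. By Leibniz's formula, \eqref{Grad} and~\eqref{Om}, we obtain
\begin{equation} \label{Leib}
\begin{split}
e^{-il\Omega S+i\nu t}\cP w={}&c\,(\Delta+\nu)W_mh_\Lambda-2l\Omega S_zc\,W_m\cD_\xi h\\
&+\bigl[(2m-{\rm v})(ic_z-l\Omega S_zc)-(l^2-l)\Omega^2S_z^2c\bigr]W_mh_\Lambda\\
&+i\Omega\,(c_\tau+2lS_zc_z+lS_{zz}c)\,W_mh_\Lambda+o(\Omega).
\end{split}
\end{equation}

{\sc Step 2.} \emph{Removal of the nonresonant terms.} Let $\cR(\tau,z,\theta,\phi)$ be a continuous map on $[0,\tau_*]\times\T\times\Gamma\times\T$, with values in the space of continuous functions $h(x,Y)$ normed by $\sup(1+|Y|)^d|h|$. We denote by $[\cR]$ the function $\zeta(y)\cR$ evaluated at
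\[
\tau=\Omega t,\quad z=x-{\rm v}t,\quad\theta_j=m_jx-\nu_jt,\quad\phi=\Omega S(\tau,z),\quad Y=\Lambda^{\frac12}y .
\]
Note that $\|[\cR]\|_*$ is bounded by a constant times the supremum norm of $\cR$. Let $\cR_{q,n,l}(\tau)$ be the coefficient of $e^{i(qz+n\cdot\theta+l\phi)}$ in the Fourier series of $\cR$. We assume that it vanishes unless $\sum n_j=1$, that $\cR$ is independent of $x$ in the case of the sphere, and that
\begin{equation} \label{Orth}
\langle\cR_{q,\be_0,0},\chi_0\rangle=\langle\cR_{q,\be_0,1},\chi_0\rangle=\langle\cR_{0,\be_j,0},\chi_j\rangle=0
\end{equation}
for all $q\in\Z$ and $j\ge1$. We claim that for every $\varepsilon>0$ there exists $Z$, with the regularity and support required of $U$, which tends to $0$ in $L^\infty$ and for $\|\cdot\|_*$ uniformly in time, and such that
\begin{equation} \label{Corr}
\limsup_{\Lambda\to\infty}\int_0^{\tau_*}\|\Omega^{-1}\cP Z+[\cR]\|_*\,d\tau\le\varepsilon .
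\end{equation}

By Fej\'er's theorem and linearity, we may assume that $\cR$ has only one nonzero Fourier coefficient. We approximate this coefficient in $C([0,\tau_*],L^2(\T\times\R^d))$ by a finite sum of terms $c(\tau)h$, with $c$ smooth and $h\in\cS$. If $n=\be_j$, we do so by truncating its expansion in the basis ${\mathcal B}_{\xi_j}$, and we keep only those $h$ that do occur in the expansion. It thus suffices to consider $\cR=c(\tau)e^{i(qz+n\cdot\theta+l\phi)}h$. The function $w=[\cR]$ then has the form~\eqref{Wave}, with $m=\sum n_jm_j$ and $\nu=\sum n_j\nu_j$, except that a cut-off near $z=\pi$ is needed if $l\ne0$.

When $n=\be_j$, let $E$ be the eigenvalue of $h$. By~\eqref{Lap} and~\eqref{Detune},
\[
(\Delta+\nu_j)W_{m_j}h=-\Lambda E\,W_{m_j}h+o(\Lambda).
\]
By Lemma~\ref{Beams}~(i), $E=0$ only if $h=\chi_j$. Formula~\eqref{Leib} now gives
\begin{equation} \label{Div}
\cP w=\varrho\,(Dw+o(1)),
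\end{equation}
where $\varrho=\varrho(\Lambda)$ and $D=D(\tau,z)$ are as follows.
\begin{enumerate}[(1)]
\item If $n$ is congruent to no $\be_j$, then $\varrho=\Lambda^2$ and $D=P_n(\xi)$. This is nonzero by Lemma~\ref{Freq}~(d).
\item If $n=\be_j$ and $l=0$, then $\varrho=\Lambda$ and $D=2q(\xi_0-\xi_j)-E$. This is nonzero by Lemma~\ref{Freq}~(e) if $j\ge1$ and $q\ne0$, and by~\eqref{Orth} otherwise.
\item If $n=\be_j$, $j\ge1$ and $l\ne0$, then $\varrho=\Lambda\Omega$ and $D=2l(\xi_0-\xi_j)S_z$.
\item If $n=\be_0$ and $l=1$, then $\varrho=\Lambda$ and $D=-E$. This is nonzero by~\eqref{Orth}.
\item If $n=\be_0$, $l\notin\{0,1\}$ and $E\ne0$, then $\varrho=\Lambda+\Omega^2$ and $D=-\vartheta E-(1-\vartheta)(l^2-l)S_z^2$, where $\vartheta=\lim\Lambda/\varrho$.
\item If $n=\be_0$, $l\notin\{0,1\}$ and $h=\chi_0$, we first replace $W_{m_0}\chi_0$ by $f_{m_0}$, which changes $w$ by $o(1)$. By~\eqref{Quasi} and~\eqref{Detune}, we then have $\varrho=\Omega^2$ and $D=-(l^2-l)S_z^2$.
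\end{enumerate}
In every case $\Omega/\varrho\to0$, and the zero set of $D$ is closed and has measure zero. If $l=0$, then $D$ is a constant and we take $Z=-\Omega\varrho^{-1}D^{-1}w$. If $l\ne0$, then~\eqref{Div} holds, with the same $\varrho$ and $D$, for every coefficient $c(\tau,z)$ allowed in~\eqref{Wave}. We take $Z=-\Omega\varrho^{-1}D^{-1}\psi w$, where the smooth function $\psi(\tau,z)$ is supported in $\{D\ne0,\ |z|<\pi\}$ and is close to $1$ in $L^2$. This proves~\eqref{Corr}.

{\sc Step 3.} \emph{The leading term.} Let $b(\tau)=(\rho_0/(\ell r))^{1/2}$, and let $\mathbf 1$ be the characteristic function of $(-\pi\ell,\pi\ell)$. Since $\cH$ depends on $b$ through $|b|$, the function
\[
V_0(\tau,z)=b(\tau)^{-1}\,\partial_{\overline b}\cH\bigl(b(\tau),a_0(\tau){\mathbf 1}(z),a'(\tau)\bigr)
\]
is real and bounded. Let $V_1(\tau,z)$ be smooth and real, and let $\psi\in C^\infty_{\rm c}(-\pi\ell,\pi\ell)$ with $0\le\psi\le1$. These functions are chosen below, close to $V_0$ and $\mathbf 1$ in $L^2$. Let $\Xi$ be a real solution of $\Xi_\tau+2S_z\Xi_z=V_1-\delta$ in the region $|z|\le\pi\ell r$, and set
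\[
\ba=a_0(\tau)\psi(z),\qquad\bb=b(\tau)\psi(z/r)e^{i\Xi}.
\]
These functions vanish near $z=\pi$, since $\ell r<1$, and
\[
i(\bb_\tau+2S_z\bb_z+S_{zz}\bb)-\delta\bb=-V_1\bb .
\]
We define
\[
U_0=(\ba+\bb e^{i\Omega S})e^{-i\nu_0t}f_{m_0},\qquad U_j=a_j(\tau)e^{-i\nu_jt}f_{m_j}\quad(j\ge1).
\]
Property~\eqref{Ap3} follows from Lemma~\ref{Beams} and~\eqref{Actions}. Each derivative of $U_j$ costs at most a factor $\Lambda$, and $\Lambda^{-2}(1-\Delta)U_j=\xi_j^2U_j+o(1)$. Since the $\xi_j^2$ are distinct, \eqref{Ap4} follows from the spectral theorem.

The function $F$ is Lipschitz on bounded sets. Hence, by~\eqref{Leib}, \eqref{Quasi} and~\eqref{Detune},
\[
\Omega^{-1}\cP\sum_jU_j+F\Bigl(\sum_jU_j\Bigr)=[\cR]+o(1),
\]
where
\begin{multline*}
\cR=(i\ba_\tau-\delta\ba)e^{i\theta_0}\chi_0-\bb e^{i(\theta_0+\phi)}\bigl(V_1+2S_z(\cD_{\xi_0}-\beta')\bigr)\chi_0\\
+\sum_{j\ge1}i\frac{da_j}{d\tau}e^{i\theta_j}\chi_j+F(\cU(\bb,\ba,a')).
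\end{multline*}
We introduce the continuous functions
\begin{align*}
R_0(\tau,z)&=i\ba_\tau-\delta\ba+\partial_{\overline{a_0}}\cH(\bb,\ba,a'),\\
R_b(\tau,z)&=-V_1\bb+\partial_{\overline b}\cH(\bb,\ba,a'),\\
R_j(\tau)&=i\frac{da_j}{d\tau}+\int_\T\partial_{\overline{a_j}}\cH(\bb,\ba,a')\,dz\qquad(j\ge1).
\end{align*}
By the definitions of $\cH$ and $\beta'$, the map
\[
\widetilde\cR=\cR-R_be^{i(\theta_0+\phi)}\chi_0-\sum_{j=0}^JR_je^{i\theta_j}\chi_j
\]
satisfies~\eqref{Orth}. It also satisfies the other assumptions of Step~2, since $F(e^{i\vartheta}u)=e^{i\vartheta}F(u)$.

If we replace $\psi$ by $\mathbf 1$ and $V_1$ by $V_0$, then $R_0$, $R_b$ and the $R_j$ vanish. For $R_b$, this is the definition of $V_0$. For $R_0$, it follows from~\eqref{ODE} if $|z|<\pi\ell$, and from~\eqref{Even} otherwise. For $R_j$ it follows from~\eqref{ODE}, because the regions $|z|<\pi\ell$, $\pi\ell<|z|<\pi\ell r$ and $|z|>\pi\ell r$ have measures $\ell$, $\ell(r-1)$ and $1-\ell r$. Note that $R_0$, $|R_b|$ and $R_j$ do not depend on $\Xi$. By dominated convergence, we may therefore fix $\psi$ and $V_1$ so that
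\[
\limsup_{\Lambda\to\infty}\int_0^{\tau_*}\|[\cR-\widetilde\cR]\|_*\,d\tau\le\frac\varepsilon2 .
\]
Finally, let $Z$ be given by Step~2 for $\widetilde\cR$ and $\varepsilon/2$, and let $U=\sum U_j+Z$. Then~\eqref{Ap2} holds. Since $0\le\psi\le1$ and $Z\to0$, estimate~\eqref{Ap1} holds with $C_0$ independent of $\varepsilon$.
\end{proof}

\section{Proof of Theorems~$\ref{Infl}$ and~$\ref{Nonex}$} \label{SProof}

We call \emph{regular} a function $V\in L^\infty((0,T),H^2\cap L^\infty)\cap W^{1,\infty}((0,T),L^2)$ that is supported in a fixed compact subset of $M$. The following estimate requires no bound on $u$ other than that of its mass. It relies on a variant of an inequality of Cazenave and Haraux~\cite{CH}.

\begin{lem} \label{Weak}
Let $u$ be a weak solution of~\eqref{NLS} on $[0,T]$, let $V$ be regular, and set $R=\cP V+g(V)$. Then
\[
\|u(T)-V(T)\|_{L^2}\le e^{|\lambda|T\|V\|_{L^\infty}^\alpha}\Bigl(\|\varphi-V(0)\|_{L^2}+\int_0^T\|R\|_{L^2}\,dt\Bigr).
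\]
\end{lem}

\begin{proof}
Since $\alpha\le1$, we have $|y^\alpha-z^\alpha|\le z^{\alpha-1}|y-z|$ for $y\ge0$ and $z>0$. We apply this with $y=(\kappa+|u|^2)^{1/2}$ and $z=(\kappa+|V|^2)^{1/2}$, and we obtain
\begin{equation} \label{Point}
|\im(g(u)\overline V+g(V)\overline u)|=|\lambda|\,|y^\alpha-z^\alpha|\,|\im((u-V)\overline V)|\le|\lambda|\,|V|^\alpha|u-V|^2 .
\end{equation}
Set $e(t)=\|\varphi\|_{L^2}^2-2\re\int u\overline V+\|V\|_{L^2}^2$. Then $e\ge\|u-V\|^2_{L^2}$, with equality at $t=0$. Since $g(u)\in L^\infty((0,T),L^1_{\rm loc})$, we may use $V$ as a test function, after mollification. This shows that $e$ is Lipschitz and that
\[
e'=2\im\int\bigl(g(u)\overline V+g(V)\overline u\bigr)+2\im\int R\,(\overline V-\overline u).
\]
By~\eqref{Point}, $e'\le2|\lambda|\,\|V\|_{L^\infty}^\alpha e+2\|R\|_{L^2}e^{1/2}$, and we conclude with Gronwall's lemma.
\end{proof}

Theorem~\ref{Infl} is the case $v=0$ of the next lemma.

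\begin{lem} \label{Near}
Under the assumptions of Theorem~$\ref{Infl}$, let $v$ be a regular solution of $\cP v+g(v)=0$ on $[0,T_0]$, and let $0<\varepsilon<T_0$. There exist $\varphi\in v(0)+C^\infty_{\rm c}(M)$ and $0<T<\varepsilon$ such that $\|\varphi-v(0)\|_{H^s}<\varepsilon$ and every weak solution of~\eqref{NLS} on $[0,T]$ satisfies $\|u(T)-v(T)\|_{H^s}>1/\varepsilon$.
\end{lem}

\begin{proof}
Given $0<\eta<1/4$, we apply Lemmas~\ref{Freq} and~\ref{Transfer}, and we set
\[
K=\eta^{-\frac14}\Sigma_+^{-\frac12},\qquad A=(2\pi)^{-\frac12}K\Lambda^{\frac d4-s},\qquad\Omega=A^\alpha .
\]
Thus $\Lambda^s\|Af\|_{L^2}=K\|f\|_*$ for all $f$. By~\eqref{Hs} and~\eqref{Hrange},
\[
0<\alpha\Bigl(\frac d4-s\Bigr)\le\frac{N-1-4s}{N-2s}<1,
\]
so~\eqref{Om} holds and $T=\tau_*/\Omega\to0$. We apply Lemma~\ref{Approx} with a tolerance $\varepsilon'>0$, and we let
\[
\varphi=v(0)+A\sum_jU_j(0),\qquad V=v+AU .
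\]
By~\eqref{Ap3}, \eqref{Ap4}, Lemma~\ref{Transfer} and Lemma~\ref{Freq}~(c),
\begin{equation} \label{Small}
\limsup_{\Lambda\to\infty}\|\varphi-v(0)\|_{H^s}^2\le K^2\bigl((\sqrt2+\sqrt{\rho_0})^2\xi_0^{2s}+2\eta\Sigma_++\Sigma_-\bigr)\le C\eta^{\frac12},
\end{equation}
where $C$ depends only on $\alpha$.

Next, we estimate
\[
R=\cP V+g(V)=A\bigl(\cP U+\Omega F(U)\bigr)+g(v+AU)-g(v)-F(AU).
\]
The difference $g'-F'$ is bounded, and $F'$ is H\"older continuous of exponent $\alpha$ (see~\cite[Remark~2.3]{CFH}). Therefore,
\[
|g(v+w)-g(v)-F(w)|\le|w|\int_0^1|g'(v+\vartheta w)-F'(\vartheta w)|\,d\vartheta\le C(1+|v|^\alpha)|w| .
\]
Since $T\to0$, it follows from~\eqref{Ap1} and~\eqref{Ap2} that $\limsup\Lambda^s\int_0^T\|R\|_{L^2}\le K\varepsilon'$. Moreover, $\limsup T\|V\|_{L^\infty}^\alpha\le\tau_*C_0^\alpha$ and $\Lambda^s\|\varphi-V(0)\|_{L^2}\to0$. Lemma~\ref{Weak} now shows that, uniformly over all weak solutions,
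\begin{equation} \label{Close}
\limsup_{\Lambda\to\infty}\Lambda^s\Bigl\|u(T)-v(T)-A\sum_jU_j(T)\Bigr\|_{L^2}\le Ke^{|\lambda|\tau_*C_0^\alpha}\varepsilon' .
\end{equation}
Let $f(y)=\min\{y,\max_j\xi_j^2\}^{s/2}$. This function is bounded, and $\|w\|_{H^s}\ge\Lambda^s\|f(\Lambda^{-2}(1-\Delta))w\|_{L^2}$ for all $w\in L^2$. By~\eqref{Close}, \eqref{Ap3}, \eqref{Ap4} and the inequality $\sigma(\tau_*)\ge1/4$,
\begin{equation} \label{Large}
\liminf_{\Lambda\to\infty}\|u(T)-v(T)\|_{H^s}\ge\frac12\eta^{-\frac14}-K\|f\|_{L^\infty}e^{|\lambda|\tau_*C_0^\alpha}\varepsilon' .
\end{equation}
The coefficient of $\varepsilon'$ does not depend on $\varepsilon'$. The lemma follows from~\eqref{Small} and~\eqref{Large} by choosing first $\eta$ small, then $\varepsilon'$ small, and finally $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Nonex}$]
For $n\ge1$, let ${\mathcal A}_n$ be the set of $\varphi\in H^s$ for which there is a weak solution on $[0,1/n]$ with $\|u(t)\|_{H^s}\le n$ for all $t$. By weak continuity, every $\varphi$ that has a weak solution in some $L^\infty((0,T),H^s)$ belongs to one of these sets. By Baire's theorem, it suffices to show that ${\mathcal A}_n$ is closed and has empty interior.

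Let $\varphi_j\in{\mathcal A}_n$ converge to $\varphi$ in $H^s$, and let $u_j$ be corresponding solutions. They are bounded in $H^s$, and their time derivatives are bounded in $H^{-2}+L^1$. Since $M$ is compact and $s>0$, a subsequence converges in $C([0,1/n],L^2)$. Along this subsequence, $g(u_j)$ converges in $C([0,1/n],L^1)$. The limit is a weak solution that satisfies the same bound, so $\varphi\in{\mathcal A}_n$.

Next, every smooth initial value gives rise to a regular solution $v$, bounded in $H^s$, on some interval $[0,T_0]$. If $\kappa>0$, then $g$ is smooth, and this follows from the usual fixed point argument in $H^m$ with $m$ large. If $N\le3$, then $s<2$ and $H^2\hookrightarrow L^\infty$, and Kato's argument~\cite{Kato} applies. (The Duhamel map preserves a suitable ball of the functions in $L^\infty H^2\cap W^{1,\infty}L^2$ with the given initial value, and it is a contraction there for the distance of $L^\infty L^2$.) Applying Lemma~\ref{Near} with $\varepsilon\to0$, we see that no smooth function is interior to ${\mathcal A}_n$. Since smooth functions are dense, the proof is complete.
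\end{proof}

\section{Proof of Corollary~$\ref{Sharp}$} \label{SCor}

For $N\le3$ and $0<s<1$, condition~\eqref{Hs} follows from $\alpha\le1$. Thus~(i) is a particular case of Theorems~\ref{Infl} and~\ref{Nonex}.

To prove~(ii), we use the following estimate of~\cite{BGTbil,BGTmulti}. If $N\in\{2,3\}$ and $H_j,H_l$ are spherical harmonics of degrees $j$ and $l$, then for every $\varepsilon>0$,
\[
\|H_jH_l\|_{L^2}\le C_\varepsilon(1+\min\{j,l\})^{\frac{N-1}4+\varepsilon}\|H_j\|_{L^2}\|H_l\|_{L^2}.
\]
Given $K\ge1$ and $n\in\Z$, there are at most $C_\varepsilon K^\varepsilon$ pairs $(j,l)$ with $j\le K$ and $j(j+d)+l(l+d)=n$. Indeed, if $n\ge CK^4$ there is at most one, and otherwise the bound is the classical one for the number of representations of $4n+2d^2$ as a sum of two squares. As in~\cite{BGTbil}, Parseval's identity in time and a dyadic decomposition of $\varphi$ then give
\begin{equation} \label{Bil}
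\|(e^{it\Delta}\varphi)(e^{it\Delta}\psi)\|_{L^2((0,2\pi)\times\Sph^N)}\le C\|\varphi\|_{H^s}\|\psi\|_{L^2},
\end{equation}
since $s>(N-1)/4$. For $0<T\le1$ and $\sigma\in\{0,s\}$, let $X^\sigma\subset C([0,T],H^\sigma)$ be the Hilbert space with norm
\[
\|u\|_{X^\sigma}^2=\|u(0)\|_{H^\sigma}^2+T\|\cP u\|^2_{L^2((0,T),H^\sigma)} .
\]
By Duhamel's formula and~\eqref{Bil}, $\|uw\|_{L^2L^2}\le C\|u\|_{X^s}\|w\|_{X^0}$. Since $|g'(u)|\le C(1+|u|)$, we deduce that
\begin{equation} \label{Lip}
\|g(u)-g(v)\|_{L^2L^2}\le C(1+\|u\|_{X^s}+\|v\|_{X^s})\|u-v\|_{X^0}.
\end{equation}

As in~\cite{CFH}, we measure regularity by finite differences. Given a rotation $O$, let $\delta_Of=f\circ O-f$. Let $\mathfrak m$ be the measure $\vartheta^{-1-2s}d\vartheta$ on the rotations of angle $\vartheta\in(0,1)$ in each coordinate plane of $\R^{N+1}$. The generators of these rotations commute with $\Delta$, and the sum of their squares is $\Delta$. Since $0<s<1$, it follows that
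\[
\|f\|_{H^s}^2\approx\|f\|_{L^2}^2+\int\|\delta_Of\|_{L^2}^2\,d{\mathfrak m}(O),
\]
and the norms of $X^s$ and $X^0$ are related in the same way. Taking $v=u\circ O$ and $v=0$ in~\eqref{Lip}, we obtain $\|g(u)\|_{L^2H^s}\le C(1+\|u\|_{X^s})\|u\|_{X^s}$. Consequently, for $\varphi$ in a given ball of $H^s$ and for small $T$, the Duhamel map preserves a closed ball of $X^s$. It is a contraction of ratio $1/2$ for the distance of $X^0$, for which this ball is complete. We obtain solutions, which conserve mass because $g(u)\in L^2L^2$. Any two of them satisfy
\begin{equation} \label{LipZ}
\|u-v\|_{X^0}\le2\|u(0)-v(0)\|_{L^2}.
\end{equation}
Finally, let $\varphi_n\to\varphi$ in $H^s$, and let $u_n,u$ be the corresponding solutions. By~\eqref{LipZ}, $u_n\to u$ in $X^0$. Since the equation is invariant under rotations, \eqref{LipZ} also gives
\[
\|\delta_O(u_n-u)\|_{X^0}^2\le8\bigl(\|\delta_O\varphi_n\|^2_{L^2}+\|\delta_O\varphi\|^2_{L^2}\bigr).
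\]
The right-hand side converges in $L^1({\mathfrak m})$, and the left-hand side tends to $0$ for every $O$. By dominated convergence, $u_n\to u$ in $X^s$, hence in $C([0,T],H^s)$.

\end{document}
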